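\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}
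\title{Universality at the origin for products of random matrices\\ with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spectrum near the origin of a product of independent random matrices with i.i.d.\ entries is universal. The entries may be real, complex or quaternion, the factors may be rectangular, and no moment beyond the variance is assumed. The eigenvalues near the origin and the smallest singular values converge jointly. Their limit depends only on the symmetry class, the number of factors and the differences of their dimensions. In particular, the Pfaffian and determinantal origin limits of Ginibre products, and the Meijer $G$-kernel at the hard edge, hold for all such products. The proof expands characteristic polynomials in the singular vectors of the factors and uses row permutations in place of unitary invariance.
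\end{abstract}

\section{Introduction and main results}

Products of Ginibre matrices are among the few non-Hermitian models whose eigenvalues and singular values can both be described exactly; see the surveys \cite{AI15,BF25}. Their local statistics are of two kinds. At a regular point of the spectrum, the product behaves like a single Ginibre matrix \cite{AB12,LW16}. At the origin, where the limiting density blows up, new point processes appear, and these remember the number of factors and their shapes.

For eigenvalues, the origin limits were found in \cite{AB12} in the complex class and in \cite{Ips13,Ips15} in the symplectic class; for the real class see \cite{IK14,FI16}. Atacan, Ayg\"un and Lee \cite{AAL26} recently completed the symplectic picture by deriving the regular limits and an integral formula for the prekernel at the origin. For the singular values of complex products, Kuijlaars and Zhang \cite{KZ14} obtained the Meijer $G$-kernels, which generalize the Bessel kernel.

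The origin is thus where a product differs locally from a single matrix, and the basic question is whether its limits are universal. They do reappear in other exactly solvable models, such as products with truncated unitary matrices \cite{KKS16}. For factors with general i.i.d.\ entries, one knows the global law \cite{GT11,OS11}, a local law \cite{Ne17}, and a four moment theorem in the bulk \cite{KOV20}. Both local results stay away from the origin. For a single matrix the origin is an ordinary bulk point, covered by \cite{MO,Os25}, and universality of the smallest singular values is due to Tao and Vu \cite{TV10}. These works assume higher moments. For two or more factors with non-Gaussian i.i.d.\ entries, we know of no earlier universality theorem at the origin under any moment assumption.

In this paper, we prove such a theorem for eigenvalues and singular values together, in all three symmetry classes, assuming only that the entries are centered and have unit variance.

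\bigskip

Let $\F\in\{\R,\C,\HH\}$ and $\beta:=\dim_\R\F$. We call an $\F$-valued random variable $\xi$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\E\xi=0,\qquad \E|\xi|^2=1,\qquad \dim_\R\operatorname{span}_\R(\operatorname{supp}\xi)>\beta/2 .
\end{equation}
The last condition only identifies the symmetry class. If it fails, then multiplication on both sides by unit scalars moves $\xi$ into a smaller one of the three algebras. We do not require the real components of $\xi$ to be uncorrelated or to have equal variances. A matrix is called \emph{Gaussian} if the real components of its entries are independent $\mathcal N(0,1/\beta)$ variables.

Fix $m\ge1$, integers $\nu_1,\dots,\nu_m\ge0$, and admissible variables $\xi_1,\dots,\xi_m$. Put $\nu_0:=0$, $\boldsymbol\nu:=(\nu_1,\dots,\nu_m)$ and $N_\ell:=N+\nu_\ell$. We study
\begin{equation}
Y_N:=X_m\cdots X_1,
\end{equation}
where the factors are independent, and $X_\ell$ is an $N_\ell\times N_{\ell-1}$ matrix whose entries are i.i.d.\ copies of $\xi_\ell$. The product is square when $\nu_m=0$. Determinants and eigenvalues of quaternion matrices refer to their complex representation of twice the size. Convergence of point processes is in distribution, for the vague topology.

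Our first result concerns the eigenvalues. No rescaling is needed.

\begin{theorem}[\textbf{Eigenvalues at the origin}]\label{thm:eig}
Let $\nu_m=0$. As $N\to\infty$, the eigenvalues of $Y_N$ converge to a point process on $\C$ whose law depends only on $\F$, $m$ and $\boldsymbol\nu$. It is therefore the limit for Gaussian factors. In particular, the following hold.
\begin{enumerate}
\item \textup{\textbf{The symplectic class:}} If $\F=\HH$, the points in the upper half-plane have correlation functions
\[
\prod_{j=1}^n(\bar z_j-z_j)\,\omega(z_j)\,
\Pf\begin{bmatrix}\kappa(z_j,z_k)&\kappa(z_j,\bar z_k)\\ \kappa(\bar z_j,z_k)&\kappa(\bar z_j,\bar z_k)\end{bmatrix}_{j,k=1}^n ,
\]
where $\omega(z)=G^{m,0}_{0,m}(2^m|z|^2\,|\,2\nu_1,\dots,2\nu_m)$ is a Meijer $G$-function and
\[
\kappa(z,w)=2^m\pi^{\frac m2-1}\sum_{0\le j\le k}\frac{z^{2k+1}w^{2j}-w^{2k+1}z^{2j}}{\prod_{\ell=1}^m4^{\nu_\ell}\Gamma(\nu_\ell+j+1)\Gamma(\nu_\ell+k+\frac32)} .
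\]
\item \textup{\textbf{The complex class:}} If $\F=\C$, the limit is determinantal, with kernel $\sum_{k\ge0}(z\bar w)^k/\prod_{\ell=1}^m(k+\nu_\ell)!$ with respect to the measure $\pi^{-1}G^{m,0}_{0,m}(|z|^2\,|\,\nu_1,\dots,\nu_m)\,\mathrm d^2z$.
\end{enumerate}
\end{theorem}

Part (i) shows that the origin limit in \cite[Theorem~1.3]{AAL26}, for the parameters that arise from rectangular factors, is universal. For $\F=\R$, the theorem describes the real and the non-real eigenvalues jointly. It applies, for example, to products of random sign matrices.

Our second result concerns the singular values $s_1(Y_N)\le\dots\le s_N(Y_N)$.

\begin{theorem}[\textbf{Singular values at the hard edge}]\label{thm:sv}
As $N\to\infty$, the points $Ns_k(Y_N)^2$ converge to a point process on $[0,\infty)$ with no point at $0$, whose law depends only on $\F$, $m$ and $\boldsymbol\nu$. If $\F=\C$, the limit is determinantal with the Meijer $G$-kernel
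\[
\int_0^1G^{1,0}_{0,m+1}(ux\,|\,0,-\nu_1,\dots,-\nu_m)\;G^{m,0}_{0,m+1}(uy\,|\,\nu_1,\dots,\nu_m,0)\,\mathrm du .
\]
If $\nu_m=0$, the convergence holds jointly with that in Theorem~\ref{thm:eig}, and the joint law is universal as well.
\end{theorem}

Both theorems follow from the convergence of the random polynomials
\[
\Xi_N(z):=\det(1-zY_N^{-1}),\qquad \Upsilon_N(t):=\det\big(1+t(NY_N^*Y_N)^{-1}\big).
\]
The first is considered only when $\nu_m=0$, and both are set to $1$ if $Y_N$ is not injective. To describe the limit, we recall \cite[Theorem~1]{RR09}: for fixed $r\ge0$, the smallest singular values of a Gaussian $k\times(k+r)$ matrix, multiplied by $\sqrt k$, converge in finite-dimensional distributions to a sequence $0<\lambda_1<\lambda_2<\cdots$. We call it the \emph{hard edge process with parameter $r$}.

\begin{theorem}[\textbf{Characteristic polynomials}]\label{thm:char}
The matrix $Y_N$ is injective with probability tending to one. The pair $(\Xi_N,\Upsilon_N)$ converges in distribution, for the topology of locally uniform convergence, to a pair of random entire functions whose law depends only on $\F$, $m$ and $\boldsymbol\nu$.

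If $\boldsymbol\nu=0$, the Taylor coefficients of the limits can be realized as the limits in probability, as $K\to\infty$, of those of
\[
\det(1-zD_1G_1\cdots D_mG_m)\quad\text{and}\quad\det(1+tM^*M),\qquad M:=D_1G_1\cdots G_{m-1}D_m .
\]
Here $D_\ell=\diag(\lambda_{\ell,1}^{-1},\dots,\lambda_{\ell,K}^{-1})$ is built from a hard edge process with parameter $0$, the matrix $G_\ell$ is the $K\times K$ corner of an infinite Gaussian array, and all these objects are independent.
\end{theorem}

Thus each factor enters the limit only through its own hard edge, and neighboring factors are joined by independent Gaussian matrices. This description needs no determinantal or Pfaffian structure. Its version for general $\boldsymbol\nu$ is given by \eqref{eq:explicit} below.

\smallskip

We next describe the method and its antecedents. Permuting the rows of a factor does not change its law, so we may insert independent uniform permutations between the factors. We show that, near the origin, these act like Haar unitary matrices. Two new estimates make this possible under \eqref{eq:adm}. The first is a supermartingale bound for the kernel of a random matrix, which gives almost optimal delocalization in any fixed direction (Lemma~\ref{lem:kernel}). The second bounds permutation averages in an exterior algebra, uniformly in the degree (Lemma~\ref{lem:fock}).

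Several other ideas are borrowed. Projecting onto the kernel of most of the rows, and recovering the inverse by sampling its columns, is the method of Tao and Vu \cite{TV10}. Proving convergence of a characteristic polynomial as a random analytic function, with second moments for tightness, follows Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG22}, who worked outside the spectrum. Exterior powers were used to average characteristic polynomials over permutations in \cite{HPS18}. Delocalization of kernel vectors was known for subgaussian entries \cite{NV18}, and the order of the smallest singular value of one matrix was bounded below under finite variance in \cite{RT18}.

The argument is specific to the origin, since the law of $Y_N-z$ is not invariant under one-sided permutations when $z\neq0$. It gives no rate of convergence. It also does not give pointwise convergence of correlation functions, which need not exist for discrete entries.

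\subsection*{Organization of the paper}
Section~\ref{sec:exp} expands the two polynomials and outlines the proof. Section~\ref{sec:single} contains the estimates for a single factor, and Section~\ref{sec:perm} treats averages over permutations. The three theorems are proved in Section~\ref{sec:proof}.

\section{Minor expansion and outline of proof}\label{sec:exp}

We first fix notation. Put $f:=2$ if $\F=\HH$, and $f:=1$ otherwise. When we take determinants or exterior powers, an $n'\times n$ matrix over $\F$ is viewed as a complex $fn'\times fn$ matrix. A real matrix $A$ then becomes $A\otimes I_f$. Otherwise, ranks, traces and the norm $\|A\|_\HS^2=\sum|A_{ij}|^2$ are taken over $\F$, and scalars act on column vectors from the right. We write $A^+$ for the Moore--Penrose inverse, $\re A$ for the entrywise real part, $A[I,J]$ for a submatrix, and $\Lambda(A)=\bigoplus_p\Lambda^p(A)$ for the induced map on the exterior algebra. For a set $I$ of labels, $u_I$ is the wedge product of the vectors $u_i$ in increasing order of $i\in I$, and $s_I$ is the product of the numbers $s_i$.

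\subsection{Minor expansion}

Let $Q_\ell$ be a uniform $N_\ell\times N_\ell$ permutation matrix, independent of everything else. Since $Q_\ell X_\ell$ has the law of $X_\ell$, we take from now on
\[
Y_N=Q_mX_m\cdots Q_1X_1 .
\]
Suppose that all factors have full rank. Choose singular value decompositions over $\F$, measurably in $X_\ell$, with unitary factors $U_\ell$ on the left and $V_\ell^*$ on the right. Let
\[
\mathcal L_\ell:=\{1-f\nu_\ell,\dots,fN\},\qquad \cI_\ell:=\mathcal L_{\ell-1}\cap\mathcal L_\ell,\qquad \cK_\ell:=\mathcal L_{\ell-1}\setminus\cI_\ell,\qquad \cK'_\ell:=\mathcal L_\ell\setminus\cI_\ell .
\]
In the complex representation, label the columns $u_{\ell,i}$ of $U_\ell$ by $\mathcal L_\ell$ and the columns $v_{\ell,i}$ of $V_\ell$ by $\mathcal L_{\ell-1}$. We do this so that
\[
X_\ell v_{\ell,i}=s_{\ell,i}u_{\ell,i}\qquad(i\in\cI_\ell),
\]
with $s_{\ell,i}>0$ nondecreasing in $i$. The sets $\cK_\ell$ and $\cK_\ell'$ then label the kernels of $X_\ell$ and $X_\ell^*$. A quaternion column occupies two consecutive labels.

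For $a\ge0$, let $I_\ell$ range over the subsets of $\cI_\ell$ of size $a+f\min(\nu_{\ell-1},\nu_\ell)$. Define
\begin{equation}\label{eq:C}
\cC_{\ell,a}:=N^{f|\nu_\ell-\nu_{\ell-1}|/4}\sum_{I_\ell}s_{\ell,I_\ell}^{-1}\,v_{\ell,\cK_\ell\cup I_\ell}\,u_{\ell,\cK'_\ell\cup I_\ell}^*,
\qquad
\cT_a:=\cC_{1,a}\Lambda(Q_1^{-1})\cdots\cC_{m,a}\Lambda(Q_m^{-1}).
\end{equation}
The operator $\cC_{\ell,a}$ maps $\Lambda^{a+f\nu_\ell}\C^{fN_\ell}$ to $\Lambda^{a+f\nu_{\ell-1}}\C^{fN_{\ell-1}}$. For square factors, $\cT_a=\Lambda^a(Y_N^{-1})$. Finally, set
\[
h_a:=N^{-a-f\nu_m/2}\|\cT_a\|_\HS^2,\qquad c_a:=\Tr\cT_a,\qquad
\sigma_{\ell,i}:=\sqrt N s_{\ell,i},\qquad G_\ell:=\sqrt N\,U_\ell^*Q_\ell^{-1}V_{\ell+1}.
\]
Here $V_{m+1}:=V_1$. Statements about $c_a$ and $G_m$ always assume $\nu_m=0$.

\begin{proposition}[\textbf{Expansion of the characteristic polynomials}]\label{prop:exp}
Up to nonzero factors that do not depend on $t$ or $z$, the polynomials $\det(Y_N^*Y_N+t/N)$ and $\det(Y_N-z)$ equal $\sum_ah_at^a$ and $\sum_ac_a(-z)^a$. Moreover,
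\begin{equation}\label{eq:explicit}
h_a=\sum_{I_1,I_m}\Big|\sum_{I_2,\dots,I_{m-1}}w(I_1,\dots,I_m)\Big|^2,\qquad
c_a=\sum_{I_1,\dots,I_m}w(I_1,\dots,I_m)\det G_m[I_m,I_1],
\end{equation}
where
\[
w(I_1,\dots,I_m):=\prod_{\ell=1}^m\sigma_{\ell,I_\ell}^{-1}\prod_{\ell=1}^{m-1}\det G_\ell[\cK'_\ell\cup I_\ell,\ \cK_{\ell+1}\cup I_{\ell+1}] .
\]
For $m=1$ there is a single summation, over $I_1$.
\end{proposition}

\begin{proof}
The coefficient of $t^a$ in $\det(Y_N^*Y_N+t)$ is $\|\Lambda^{fN-a}(Y_N)\|_\HS^2$. The coefficient of $(-z)^a$ in $\det(Y_N-z)$ is $\Tr\Lambda^{fN-a}(Y_N)$. With $J_\ell:=\cI_\ell\setminus I_\ell$, we have
\[
\Lambda^{fN-a}(X_\ell)=s_{\ell,\cI_\ell}\sum_{I_\ell}s_{\ell,I_\ell}^{-1}\,u_{\ell,J_\ell}v_{\ell,J_\ell}^* .
\]
In the product, consecutive factors are joined by minors of the unitary matrix $W_\ell:=V_{\ell+1}^*Q_\ell U_\ell$. Jacobi's identity for complementary minors gives
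\[
\det W_\ell[J_{\ell+1},J_\ell]=\pm\det W_\ell\cdot\det W_\ell^{-1}[\cK'_\ell\cup I_\ell,\ \cK_{\ell+1}\cup I_{\ell+1}].
\]
The sign is $-1$ raised to the sum of the labels in the two sets on the right. Each $I_\ell$ that is summed inside the trace, or inside a matrix element, enters these signs twice. Hence the signs contribute only a constant to the trace, and nothing to the norm.

The same minors of $W_\ell^{-1}=N^{-1/2}G_\ell$ arise when $\cT_a$ is expanded. This proves the first assertion. For \eqref{eq:explicit}, we count powers of $N$. The factor $\cC_{\ell,a}$ contributes $N^{a/2+f(\nu_{\ell-1}+\nu_\ell)/4}$, and a minor of $W_\ell^{-1}$ contributes $N^{-(a+f\nu_\ell)/2}$.
\end{proof}

\subsection{Outline of the proof}

Keep only the terms of \eqref{eq:explicit} in which all labels are at most $fK$. What remains is a fixed polynomial in finitely many numbers $\sigma_{\ell,i}^{-1}$ and finitely many entries of the $G_\ell$. We show that the $\sigma_{\ell,i}$ converge to hard edge processes, and that the entries of $G_\ell$ become Gaussian. The second fact is a central limit theorem for the permutation $Q_\ell$, and it requires delocalized singular vectors.

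The main difficulty is to remove the cutoff. The terms of $c_a$ cannot be summed in absolute value, since $\sigma_{\ell,i}$ grows only linearly in $i$. We use the cancellation produced by the permutations instead. A second moment bound over the $Q_\ell$ controls both the discarded labels and the coefficients of high degree.

\section{Asymptotic analysis of a single factor}\label{sec:single}

In this section, all random matrices have i.i.d.\ entries with the law of one admissible variable $\xi$. Constants may depend on this law. Note that $\bar\xi$ is admissible too. We fix $\eps:=1/100$, write $\one$ for the vector of ones, and put
\[
\cE:=\{e_1,\dots,e_n,\one/\sqrt n\}\subset\F^n .
\]
The phrase ``with high probability'' means with probability tending to one. For a subspace $L\subset\F^n$, let
\[
\iota(L):=\sup\big\{\,\big|\|\re w\|^2-1/\beta\big|\,:\ w\in L,\ \|w\|=1\big\}.
\]
This measures how evenly the vectors of $L$ are spread over the $\beta$ real components. It vanishes if $\F=\R$.

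\subsection{Random kernels}

\begin{lemma}\label{lem:quad}
Let $x$ be a random row of length $n$. Let $M\ne0$ range over deterministic quaternion matrices with $n$ columns, where $n$ is arbitrary.
\begin{enumerate}
\item The variables $\|Mx^*\|^2/\|M\|_\HS^2$ have mean one and are uniformly integrable.
\item There is a sequence $\delta_d\to0$ such that $\E|xMx^*-\E\,xMx^*|\le\delta_d\sqrt d\,\|M\|_\HS$ whenever $M$ is square and has rank at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\delta\in(0,1)$, write $\xi=\xi'+\xi''$, where both parts are centered, $\xi'$ is bounded and $\E|\xi''|^2\le\delta^2$. Split $x=x'+x''$ accordingly. By independence,
\[
\E\|Mx^*\|^2=\|M\|_\HS^2,\qquad \E\|Mx'^*\|^4\le C_\delta\|M\|_\HS^4,\qquad \E\|Mx''^*\|^2\le\delta^2\|M\|_\HS^2 .
\]
This gives (i). For (ii), the variance of $x'Mx'^*$ is at most $C_\delta\|M\|_\HS^2$. If $P$ is the projection onto the range of $M$, then
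\[
|xMx^*-x'Mx'^*|\le\|Px''^*\|\,\|Mx^*\|+\|Px'^*\|\,\|Mx''^*\| .
\]
The right side has mean at most $3\delta\sqrt d\,\|M\|_\HS$.
\end{proof}

\begin{lemma}[\textbf{Delocalization of kernels}]\label{lem:kernel}
Let $Z$ be a random matrix with $n$ columns and any number of rows. Let $P$ be the orthogonal projection onto $\ker Z$, and let $d$ be the rank of $P$.
\begin{enumerate}
\item For every $D>0$ and every deterministic unit vector $e$, we have $\PP(\|Pe\|^2>n^{\eps-1}d)\le C_Dn^{-D}$.
\item For fixed $d_1$ and $\delta>0$, we have $\PP(1\le d\le d_1,\ \iota(\ker Z)>\delta)\to0$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We add the rows one at a time. Let $P$ now denote the current projection, $d$ its rank and $x$ the next row. The next projection is $P'=P-\phi\phi^*$, where $\phi:=Px^*/\|Px^*\|$, or $\phi:=0$ if $Px^*=0$. Below, expectations are over $x$, and $o(1)$ refers to $d\to\infty$, uniformly in $n$ and $P$. By Lemma~\ref{lem:quad}(ii),
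\begin{equation}\label{eq:conc}
\|Px^*\|^2=(1+o(1))d\qquad\text{with probability }1-o(1).
\end{equation}

(i) Let $q:=\|Pe\|^2>0$ and $u:=Pe/\sqrt q$. The next value of $q$ is $q(1-t)$, where $t:=|\phi^*u|^2\in[0,1]$. With probability $1-o(1)$, both \eqref{eq:conc} and $|xu|^2\le\sqrt d$ hold. On this event,
\[
t=(1+o(1))|xu|^2/d=o(1).
\]
By Lemma~\ref{lem:quad}(i), the event carries all but $o(1)$ of the mean of $|xu|^2$. So, for every fixed $p\ge2$,
\[
\E\big[1-(1-t)^p\big]\ge\frac{p-o(1)}d .
\]
Hence there is $d_0$ such that $\E(1-t)^p\le(1-1/d)^{p-1}$ for $d>d_0$. Since $q$ never increases and $d$ drops by at most one, the process
\[
q^p/\max(d,d_0)^{p-1}
\]
is a supermartingale. Its initial value is at most $n^{1-p}$. On the event in (i), its final value exceeds $c_pn^{p(\eps-1)}$. Markov's inequality bounds the probability by $C_pn^{1-p\eps}$, and $p$ is arbitrary.

(ii) We may assume $\F\neq\R$, and we regard $\C$ as a subalgebra of $\HH$. If $\F=\C$, let $\mathcal V:=\C\mathbf j$ and $\mathcal Q:=\{\mathbf j\}$. If $\F=\HH$, let $\mathcal V$ be the imaginary quaternions and $\mathcal Q:=\{\mathbf i,\mathbf j,\mathbf k\}$. Put
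\[
\varrho:=\max\{|\E\,\xi b\bar\xi|:\ b\in\mathcal V,\ |b|=1\}.
\]
If $\varrho=1$, then $\xi b=b'\xi$ almost surely for some fixed units $b,b'\in\mathcal V$. This confines $\xi$ to a real subspace of dimension $\beta/2$. Hence $\varrho<1$ by \eqref{eq:adm}.

Fix $b\in\mathcal Q$, and set $M:=PbP$ and $T:=\|M\|_\HS^2$. Since $M^*=-M$, the next value $T'$ satisfies
\begin{equation}\label{eq:T}
T-T'=2\|M\phi\|^2-|\phi^*M\phi|^2\ge0 .
\end{equation}
The number $\sum_iM_{ii}$ lies in $\mathcal V$. Its modulus is at most $\sqrt{dT}$, because $\re\Tr(\bar cPM)\le\|P\|_\HS\|M\|_\HS$ for every unit quaternion $c$. Thus $|\E\,xMx^*|\le\varrho\sqrt{dT}$. By Lemma~\ref{lem:quad}(ii), with probability $1-o(1)$ we have both \eqref{eq:conc} and $|xMx^*|\le(\varrho+o(1))\sqrt{dT}$. Restricting \eqref{eq:T} to this event and using Lemma~\ref{lem:quad}(i), we get
\[
\E(T-T')\ge(2-\varrho^2-o(1))\,T/d .
\]
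Choose $\alpha\in(1,2-\varrho^2)$. As before, $T/\max(d,d_0)^\alpha$ is a supermartingale for a suitable $d_0$. It starts from at most $n^{1-\alpha}\to0$. So the final value of $T$ tends to zero in probability on the event $d\le d_1$.

It remains to relate $T$ to $\iota$. For a unit vector $w\in\C^n$, we have $2\|\re w\|^2=1+\re(w^{\mathsf T}w)$ and $|w^{\mathsf T}w|=|w^*\mathbf jw|$. For a unit vector $w\in\HH^n$, we have $4\|\re w\|^2=1+\sum_{b\in\mathcal Q}\re(\bar b\,w^*bw)$. In both cases, $\iota(\ker Z)\le\max_{b\in\mathcal Q}\|PbP\|_\HS$.
\end{proof}

\begin{lemma}\label{lem:clt}
A random $n\times n$ matrix is invertible with high probability. Moreover, fix $d,k\ge1$. Let $Z$ and $T$ be independent random matrices of sizes $(n-d)\times n$ and $k\times n$. Let the columns of $V$ be an orthonormal basis of $\ker Z$, chosen as a function of $Z$. Then $TV$ converges in distribution to a Gaussian $k\times d$ matrix.
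\end{lemma}

\begin{proof}
Condition on $Z$, and suppose that it has full rank. For a row $x$ of $T$ and a unit vector $w\in\ker Z$, the variable $\re(xw)=\sum_i\re(\xi^{(i)}w_i)$ is a sum of independent centered terms. Its variance is $\E\|\re(w\xi)\|^2$, which differs from $1/\beta$ by at most $\iota(\ker Z)$. By Lemma~\ref{lem:kernel}, both $\iota(\ker Z)$ and $\sup_w\max_i|w_i|$ tend to zero in probability on the full rank event. Lindeberg's theorem therefore gives the Gaussian limit of $TV$ on this event.

Let $p_0<1$ be the largest mass of an atom of $\xi$. In a $j$-dimensional space of rows, some $j$ coordinates determine all the others. So a random row lies in such a space with probability at most $p_0^{n-j}$. Consequently, $Z$ fails to have full rank with probability at most $\sum_{j>d}p_0^j$.

Take $k=d$. The square matrix formed by $T$ and $Z$ is invertible if $Z$ has full rank and $TV$ is invertible. Letting first $n\to\infty$ and then $d\to\infty$ proves the first assertion. It follows that $Z$ has full rank with high probability for every $d$, which completes the proof of the second.
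\end{proof}

\begin{lemma}\label{lem:neg}
Let $24\le d\le n^{1/3}$. Let $Z$ be a random $(n-d)\times n$ matrix, and let $y_j$ be the columns of $Z^+$. There is an event $\cG$ of high probability, determined by $Z$, on which $Z$ has full rank and for which
\[
\E\big[\|y_j\|^6;\cG\big]\le Cd^{-3},\qquad \E\big[|e^*y_j|^2;\cG\big]\le Cn^{\eps-1}d^{-1/2}\qquad(e\in\cE).
\]
In particular, $\E[\|Z^+\|_\HS^2;\cG]\le Cn/d$. The constant $C$ does not depend on $d$.
\end{lemma}

\begin{proof}
We begin with a small ball estimate. Let $V$ be a deterministic $n\times24$ matrix with orthonormal columns, whose rows have norm at most $n^{-3/10}$. Let $x$ be a random row. The real quadratic form $y\mapsto\E(\re xVy)^2$ on $\F^{24}$ is at most $\|y\|^2$ and has trace $24$. So it is at least $\|y\|^2/8$ on some real subspace of dimension $12$.

For small $b\in\F$, Taylor's formula on the span of $\operatorname{supp}\xi$ gives $|\E e^{\mathrm i\re(\xi b)}|\le\exp(-\frac14\E(\re\xi b)^2)$. Hence, for large $n$,
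\[
|\E e^{\mathrm i\re(xVy)}|\le e^{-\|y\|^2/32}
\]
for all $y$ in that subspace with $\|y\|\le n^{1/4}$. Esseen's inequality \cite{Es68} states that a random vector $S\in\R^{12}$ satisfies $\PP(\|S\|\le\rho)\le C\rho^{12}\int_{\|y\|\le1/\rho}|\E e^{\mathrm i\langle y,S\rangle}|\,\mathrm dy$. It yields
\begin{equation}\label{eq:ball}
\PP(\|xV\|\le\rho)\le C\rho^{12}\qquad(\rho\ge n^{-1/4}).
\end{equation}

Let $x_j$ be the rows of $Z$, and let $P_j$ project onto the common kernel of the rows other than $x_j$. If $Z$ has full rank, then
\[
y_j=P_jx_j^*/\|P_jx_j^*\|^2 .
\]
Let $\cG_j$ be the event that $P_j$ has rank $d+1$ and that $\|P_je\|^2\le n^{\eps-1}(d+1)$ for all $e\in\cE$. This event is independent of $x_j$. On it, the range of $P_j$ contains $g:=\lfloor(d+1)/24\rfloor$ mutually orthogonal frames $V^{(1)},\dots,V^{(g)}$ to which \eqref{eq:ball} applies. Let $\cG$ be the event that all $\cG_j$ hold and that $\|P_jx_j^*\|\ge n^{-1/4}$ for all $j$. It implies that $Z$ has full rank. It has high probability by Lemmas~\ref{lem:kernel} and \ref{lem:clt}, \eqref{eq:ball} and a union bound.

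Condition on the rows other than $x_j$, and assume $\cG_j$. By convexity,
\[
\|P_jx_j^*\|^{-6}\le g^{-4}\sum_{i=1}^g\|x_jV^{(i)}\|^{-6}.
\]
On the event that all $\|x_jV^{(i)}\|$ are at least $n^{-1/4}$, the right side has mean at most $Cg^{-3}$ by \eqref{eq:ball}. The complementary event has probability at most $Cgn^{-3}$. On $\cG$, it therefore contributes at most $Cgn^{-3}n^{3/2}\le Cg^{-3}$. This proves the first bound. For the second, use
\[
|e^*y_j|^2\le\|P_je\|\cdot|x_jP_je|\cdot\|P_jx_j^*\|^{-3}
\]
and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Small singular values and their vectors}

Let $X$ be a random $n'\times n$ matrix, where $n-N$ and $n'-N$ are fixed. By Lemma~\ref{lem:clt}, it has full rank with high probability, and we work on this event. Let $s_1\le s_2\le\cdots$ be its nonzero singular values over $\F$. Define the positive definite $n\times n$ matrix $B=B(X)$ by
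\[
B^2=X^+(X^+)^*+NP_{\ker X},
\]
where $P_{\ker X}$ is the projection onto the kernel. Let $L_K$ be the span of $\ker X$ and the right singular vectors for $s_1,\dots,s_K$. Let $B^{>K}$ be the restriction of $B$ to $L_K^\perp$. For any positive semidefinite $n\times n$ matrix $B$, put
\begin{equation}\label{eq:eta}
\eta(B):=\frac1n\Big(\one^*B\one+\Tr B+\sum_{i=1}^n(B_{ii}+B_{ii}^2)(B^2)_{ii}\Big).
\end{equation}

\begin{proposition}[\textbf{The hard edge of one factor}]\label{prop:single}
As $N\to\infty$, the following hold.
\begin{enumerate}
\item The sequence $(\sqrt Ns_i)_{i\geq1}$ converges in finite-dimensional distributions to the hard edge process with parameter $|n-n'|$.
\item The variables $\|B\|_\HS^2/N$ are tight, and $\lim_{K\to\infty}\limsup_N\PP(\|B^{>K}\|_\HS^2>\delta N)=0$ for every $\delta>0$.
\item We have $\eta(B)\to0$ in probability.
\item For fixed $K$, we have $\iota(L_K)\to0$ in probability. With high probability, the projection of every $e\in\cE$ onto $L_K$ has norm at most $n^{-2/5}$.
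\end{enumerate}
\end{proposition}

\begin{proof}
For $d\ge\max(0,n-n')$, let $Z_d$ consist of the last $n-d$ rows of $X$.

(i) Passing to $X^*$ if necessary, we assume $r:=n-n'\ge0$. Fix $d>\max(r,24)$. Let $Z:=Z_d$, let $T$ consist of the first $k:=d-r$ rows, and put $\Gamma:=TV$ with $V$ as in Lemma~\ref{lem:clt}. Minimizing the norm of a solution of $Xc=b$ gives
\begin{equation}\label{eq:block}
X^+=V\Gamma^+\,(I,\,-TZ^+)+(0,\,Z^+).
\end{equation}
Let $g_1,\dots,g_{n'}$ be the columns of $X^+$. The first $k$ have norm at most $\|\Gamma^+\|$, which is tight by Lemma~\ref{lem:clt}. The others have norms at most $\|y_j\|+\|\Gamma^+\|\,\|Ty_j\|$, where $y_j$ are the columns of $Z^+$. The matrix $T$ is independent of $Z$. So Lemmas~\ref{lem:quad}(i) and \ref{lem:neg} show that the variables $\|y_j\|^2+\|Ty_j\|^2$, restricted to $\cG$, are uniformly integrable. Using this for one fixed $d$, we obtain
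\begin{equation}\label{eq:UI}
\lim_{R\to\infty}\limsup_{N\to\infty}\PP\Big(\frac1{n'}\sum_{j:\,\|g_j\|>R}\|g_j\|^2>\delta\Big)=0\qquad(\delta>0).
\end{equation}

Now let $d$ vary, and put $H_k:=k^{-1}\sum_{j\le k}g_jg_j^*$. The $g_j$ are exchangeable. So $(H_k,H_{n'})$ keeps its law if we replace the first $k$ indices by a uniform sample without replacement. Conditionally on $X$, the mean of $\|H_k-H_{n'}\|_\HS$ is then at most
\[
\frac{R^2}{\sqrt k}+\frac2{n'}\sum_{j:\,\|g_j\|>R}\|g_j\|^2 .
\]
By \eqref{eq:UI}, this distance tends to zero in probability as first $N\to\infty$ and then $k\to\infty$. The nonzero eigenvalues of $H_{n'}$ are $1/(n's_i^2)$. By \eqref{eq:block}, those of $H_k$ are $1/(k\,s_i(\Gamma)^2)$, and $\Gamma$ converges to a Gaussian $k\times(k+r)$ matrix. Weyl's inequality and the definition of the hard edge process now prove (i).

(ii) Since $X^*X\ge Z_d^*Z_d$, the $(d+i)$-th smallest eigenvalue of $X^*X$ is at least $s_i(Z_d)^2$. Thus $\|B^{>d}\|_\HS\le\|Z_d^+\|_\HS$. Lemma~\ref{lem:neg} gives the second assertion, and the first then follows from (i).

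(iii) We first show that, with high probability,
\begin{equation}\label{eq:Be}
\|Be\|\le n^\eps\qquad\text{for all }e\in\cE .
\end{equation}
Suppose $n'\le n$. Let $P_j$ project onto the common kernel of all rows of $X$ but the $j$-th. Its rank is $n-n'+1$, and its range contains both $\ker X$ and the $j$-th column of $X^+$. Hence
\[
\|Be\|^2\le\max_j\|P_je\|^2\,\|B\|_\HS^2 .
\]
So \eqref{eq:Be} follows from Lemma~\ref{lem:kernel}(i) and part (ii). If $n'>n$, then $B^2\le B(Z_0)^2$, and the square case applies.

Take $d:=\lfloor n^{1/3}\rfloor$ and $Z:=Z_d$, and let $P$ project onto $\ker Z$. The eigenvalue comparison in (ii) and Lemma~\ref{lem:neg} give, with high probability,
\[
\Tr B\le\sqrt d\,\|B\|_\HS+\sqrt n\,\|Z^+\|_\HS\le n^{5/6+\eps}.
\]
By \eqref{eq:Be}, the sum over $i$ in \eqref{eq:eta} is at most $2n^{3\eps}\Tr B=o(n)$.

It remains to bound $e^*Be$ for $e=\one/\sqrt n$. Let $E$ be the spectral projection of $B$ onto $(n^{-1/24},\infty)$. A unit vector $v$ in its range satisfies $\|Zv\|\le\|Xv\|\le n^{1/24}$ and $v=Pv+Z^+Zv$. Lemmas~\ref{lem:kernel}(i) and \ref{lem:neg} therefore give, with high probability,
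\[
\|Ee\|\le\|Pe\|+n^{1/24}\|e^*Z^+\|\le n^{\eps-1/3}+n^{\eps-1/24}.
\]
Hence $e^*Be\le n^{-1/24}+\|Be\|\,\|Ee\|\to0$ in probability.

(iv) The projection of $e$ onto $L_K$ has norm at most $\|Be\|\max(s_K,N^{-1/2})$. So the second assertion follows from \eqref{eq:Be} and (i). For the first, fix a large $d$. A unit vector $w\in L_K$ is at distance
\[
\|Z_d^+Z_dw\|\le\|Z_d^+\|_\HS\,s_K
\]
from $\ker Z_d$. By Lemma~\ref{lem:neg} and (i), this bound tends to zero in probability as first $N\to\infty$ and then $d\to\infty$. For fixed $d$, Lemma~\ref{lem:kernel}(ii) gives $\iota(\ker Z_d)\to0$ in probability. The assertion follows.
\end{proof}

\section{Averages over permutations}\label{sec:perm}

\subsection{Invariant vectors in the exterior algebra}

Let $\Pi$ be the average of $\Lambda(Q\otimes I_{2f})$ over all $n\times n$ permutation matrices $Q$. It is the orthogonal projection onto the invariant vectors of $\Lambda(\C^n\otimes\C^{2f})$. For a positive semidefinite $n\times n$ matrix $B$ over $\F$, define
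\[
\theta_p(B):=\Tr\big[\Pi\,\Lambda^p(4\re B\otimes I_{2f})\big].
\]
The factor $4$ comes from the inequality
\begin{equation}\label{eq:dom}
B\le\sum_{b\in\{1,\mathbf i,\mathbf j,\mathbf k\}}\bar bBb=4\re B .
\end{equation}

\begin{lemma}[\textbf{Bounds on the invariant subspace}]\label{lem:fock}
The following bounds hold uniformly in $n$.
\begin{enumerate}
\item For each $p$, we have $\theta_p(B)\le C_p\,(1+\eta(B)+\|B\|_\HS^2/n)^p$.
\item For each $R\ge1$, there is $\delta_R>0$ with the following property. If $\eta(B)\le\delta_R$ and $\|B-B_0\|_\HS^2\le\delta_Rn$ for some matrix $B_0$ of rank at most $K$, then
\[
\sum_{p\ge0}R^p\theta_p(B)\le C_{R,K}\,(1+\|B\|_\HS^2/n)^{24K}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A:=\re B$ and $\eta:=\eta(B)$. Then $\eta(A)\le\eta$ and $\|A\|_\HS\le\|B\|_\HS$. Write $\|\alpha\|_A:=\|\Lambda(A^{1/2}\otimes I_{2f})\alpha\|$. Let $\mathfrak e_k$ denote the $k$-th elementary symmetric function of the eigenvalues of a matrix.

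Call a nonempty set $S\subset\{1,\dots,2f\}$ a \emph{type}. There are $\chi\le15$ types. Let $\psi_i^S:=\bigwedge_{s\in S}(e_i\otimes e_s)$. A basis monomial of the exterior algebra is a product of such vectors over distinct sites $i$. Its orbit under permutations is determined by the numbers $k_S$ of sites of each type. If $k_S\ge2$ for a type of odd size, then a transposition changes the sign of the monomial, and its average vanishes. For the remaining $\boldsymbol k=(k_S)$, with $|\boldsymbol k|:=\sum k_S\le n$, define
\[
\Psi_{\boldsymbol k}:=\sum_{(I_S)}\ \bigwedge_S\bigwedge_{i\in I_S}\psi_i^S ,
\]
where the sum runs over disjoint sets $I_S$ of sizes $k_S$. These vectors form an orthogonal basis of the range of $\Pi$. The degree of $\Psi_{\boldsymbol k}$ is $p=\sum|S|k_S$, and
\begin{equation}\label{eq:norm}
\|\Psi_{\boldsymbol k}\|^2=\frac{n!}{(n-|\boldsymbol k|)!\prod k_S!}\ge\frac{(n/\mathrm e)^{|\boldsymbol k|}}{\prod k_S!}.
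\end{equation}

To separate the types, give each site an independent uniformly random type. Let $\Omega_S$ be the set of sites that receive $S$, and put
\[
\Phi_S:=\sum_{I\subset\Omega_S,\,|I|=k_S}\ \bigwedge_{i\in I}\psi_i^S .
\]
Then $\Psi_{\boldsymbol k}=\chi^{|\boldsymbol k|}\,\E\bigwedge_S\Phi_S$. By the Cauchy--Schwarz inequality, $\|\alpha\wedge\alpha'\|^2\le\binom{j+j'}j\|\alpha\|^2\|\alpha'\|^2$ for elements of degrees $j$ and $j'$. The same holds for $\|\cdot\|_A$, since $\Lambda(A^{1/2}\otimes I_{2f})$ is multiplicative. Therefore
\begin{equation}\label{eq:split}
\|\Psi_{\boldsymbol k}\|_A\le\chi^{|\boldsymbol k|+p/2}\,\E\prod_S\|\Phi_S\|_A,
\qquad
\|\Phi_S\|_A^2=\sum_{\substack{I,J\subset\Omega_S\\ |I|=|J|=k_S}}\big(\det A[I,J]\big)^{|S|}.
\end{equation}
We bound the last sum in three cases, writing $k=k_S$.

If $|S|=2$, it is at most $\mathfrak e_k(A^2)$.

If $|S|\ge3$, we apply the Gram--Hadamard inequality $|\det A[I,J]|^2\le\prod_{i\in I}A_{ii}\prod_{j\in J}A_{jj}$ to all but two of the determinants. With $\Delta:=\diag(A_{ii}^{(|S|-2)/4})$, the sum is then at most
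\[
\mathfrak e_k\big((\Delta A\Delta)^2\big)\le\frac{\|\Delta A\Delta\|_\HS^{2k}}{k!}\le\frac1{k!}\Big(\sum_iA_{ii}^{|S|-2}(A^2)_{ii}\Big)^k\le\frac{(n\eta)^k}{k!}.
\]

If $|S|=1$, only $k=1$ needs a bound. Then $\|\Phi_S\|_A=\|A^{1/2}\one_{\Omega_S}\|$. The indicator vector $\one_{\Omega_S}$ is $\one/\chi$ plus a vector with independent, centered, bounded coordinates. Hence
\[
\E\|\Phi_S\|_A^4\le C(\one^*A\one+\Tr A)^2\le C(n\eta)^2 .
\]

There are at most four types of size one, so H\"older's inequality applies in \eqref{eq:split}. Together with \eqref{eq:norm}, this gives an absolute constant $C\geq1$ such that
\begin{equation}\label{eq:theta}
\theta_p(B)=4^p\sum_{\boldsymbol k}\frac{\|\Psi_{\boldsymbol k}\|_A^2}{\|\Psi_{\boldsymbol k}\|^2}
\le C^p\sum_{\boldsymbol k}\ \prod_{|S|=2}k_S!\,\mathfrak e_{k_S}(A^2/n)\prod_{|S|\ne2}\eta^{k_S},
\end{equation}
where the sums run over $\boldsymbol k$ of degree $p$. Part (i) follows from $k!\,\mathfrak e_k(A^2/n)\le(\|A\|_\HS^2/n)^k$.

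For (ii), take $\delta_R:=\frac12(CR)^{-4}$. Multiply \eqref{eq:theta} by $R^p$ and sum over $p$. The result is bounded by a product over types. Each type with $|S|\neq2$ contributes at most $2$. Since $\re B_0$ has rank at most $4K$, the squares of all but the $4K$ largest eigenvalues of $A$ sum to at most $\delta_Rn$. So, with $x:=(CR)^2$, each of the at most six types with $|S|=2$ contributes
\[
\sum_kk!\,x^k\,\mathfrak e_k(A^2/n)=\int_0^\infty e^{-t}\det(1+txA^2/n)\,\mathrm dt\le\int_0^\infty e^{-t/2}\big(1+tx\|B\|_\HS^2/n\big)^{4K}\,\mathrm dt .
\]
This proves (ii).
\end{proof}

\subsection{Second moments and Gaussian overlaps}

We return to the product, and write $\E_Q$ for the expectation over $Q_1,\dots,Q_m$. Fix $K\ge0$ and $\tau\in\C$. In \eqref{eq:C}, multiply every $s_{\ell,i}^{-1}$ with $i>fK$ by $\tau$. Denote the resulting objects by $\cT_a(\tau)$, $c_a(\tau)$ and $h_a(\tau)$. Let $B_\ell(\tau)$ and $B'_\ell(\tau)$ be obtained from $B(X_\ell)$ and $B(X_\ell^*)$ by multiplying the same eigenvalues by $|\tau|$.

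\begin{lemma}\label{lem:second}
Let
\[
\Theta_a(\tau):=\prod_{\ell=1}^m\theta_{2a+2f\nu_{\ell-1}}\big(B_\ell(\tau)\big)^{1/2}\,\theta_{2a+2f\nu_\ell}\big(B'_\ell(\tau)\big)^{1/2}.
\]
Then $\E_Q|c_a(\tau)|^2\le\Theta_a(\tau)$ and $\E_Qh_a(\tau)\le C_a\Theta_a(\tau)$.
\end{lemma}

\begin{proof}
We omit $\tau$, and put $p_\ell:=a+f\nu_\ell$. The matrices $B_\ell$ and $B'_\ell$ have the eigenvalue $\sqrt N$ on the kernels of $X_\ell$ and $X_\ell^*$. So \eqref{eq:C} can be written as
\[
\cC_{\ell,a}=\Lambda^{p_{\ell-1}}(B_\ell)^{1/2}\;\mathcal W_\ell\;\Lambda^{p_\ell}(B'_\ell)^{1/2},
\]
where $\mathcal W_\ell$ is a partial isometry.

Identify the tensor square of $\Lambda^{p_\ell}\C^{fN_\ell}$ with the subspace of bidegree $(p_\ell,p_\ell)$ in $\Lambda^{2p_\ell}(\C^{N_\ell}\otimes\C^{2f})$. Let $\Pi_\ell$ be the restriction of $\Pi$ to this subspace. It equals the mean of $\Lambda(Q_\ell^{-1})\otimes\Lambda(Q_\ell^{-1})$. Set
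\[
\mathcal M_\ell:=\Pi_{\ell-1}\,(\cC_{\ell,a}\otimes\overline{\cC_{\ell,a}})\,\Pi_\ell .
\]
Exterior powers preserve the order of positive semidefinite matrices. Thus \eqref{eq:dom} gives
\[
\Tr\big[\Pi_{\ell-1}\,\Lambda^{p_{\ell-1}}(B_\ell)\otimes\Lambda^{p_{\ell-1}}(\overline{B_\ell})\big]\le\theta_{2p_{\ell-1}}(B_\ell),
\]
and likewise for $B'_\ell$. By H\"older's inequality for Schatten norms, the trace norm of $\mathcal M_\ell$ is at most the $\ell$-th factor of $\Theta_a$.

The permutations are real and independent. If $\nu_m=0$, then $\Pi_0=\Pi_m$, and hence
\[
\E_Q|c_a|^2=\E_Q\Tr(\cT_a\otimes\overline{\cT_a})=\Tr(\mathcal M_1\cdots\mathcal M_m)\le\Theta_a .
\]
For the second bound, let $\Sigma_\ell:=\sum_{|I|=p_\ell}e_I\otimes e_I$. This vector is fixed by $\Pi_\ell$, and $\|\Sigma_\ell\|^2\le C_aN^{p_\ell}$. Therefore
\[
\E_Q\|\cT_a\|_\HS^2=\langle\Sigma_0,\mathcal M_1\cdots\mathcal M_m\Sigma_m\rangle\le C_aN^{a+f\nu_m/2}\,\Theta_a .\qedhere
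\]
\end{proof}

\begin{lemma}\label{lem:overlap}
Fix $K$. Conditionally on $X_1,\dots,X_m$, the blocks of the $G_\ell$ with labels at most $fK$ converge in distribution, in probability, to independent Gaussian matrices over $\F$.
\end{lemma}

\begin{proof}
The blocks are conditionally independent, so it suffices to treat one. Over $\F$, it has the form $\sqrt N\,U^*Q^{-1}V$, where $Q$ is a uniform permutation of size $n=N_\ell$. The matrices $U$ and $V$ have a fixed number of orthonormal columns, and Proposition~\ref{prop:single}(iv) applies to their ranges. Passing to subsequences, we may treat its conclusions as deterministic.

Let $M\neq0$ be a fixed matrix over $\F$, and let $U_i$ and $V_j$ denote the rows of $U$ and $V$. Then
\[
\re\Tr\big(M\sqrt N\,U^*Q^{-1}V\big)=\sum_ia_{i,\pi(i)},\qquad a_{ij}:=\sqrt N\,\re(V_jMU_i^*),
\]
where $\pi$ is uniform. We have $\max|a_{ij}|=O(n^{-3/10})$. Since $\|U^*\one\|$ and $\|V^*\one\|$ are at most $n^{1/10}$, the mean $n^{-1}\sum_{i,j}a_{ij}$ is $O(n^{-3/10})$. For the same reason, the row averages and column averages of $(a_{ij})$ have sum of squares $O(n^{-4/5})$. Finally, the bound on $\iota$ gives
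\[
\frac1n\sum_{i,j}a_{ij}^2=\frac Nn\sum_i\|\re(VMU_i^*)\|^2\longrightarrow\frac{\|M\|_\HS^2}\beta .
\]
Let $(\tilde a_{ij})$ be the doubly centered array. It follows that $\max|\tilde a_{ij}|\to0$ and $n^{-1}\sum\tilde a_{ij}^2\to\|M\|_\HS^2/\beta$. Under these two conditions, Hoeffding's combinatorial central limit theorem \cite{Ho51} states that $\sum_i\tilde a_{i,\pi(i)}$ converges to $\mathcal N(0,\|M\|_\HS^2/\beta)$. This is the law of $\re\Tr(MG)$ for a Gaussian matrix $G$. The Cram\'er--Wold theorem completes the proof.
\end{proof}

\section{Scaling limits at the singular point}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:char}}

All factors have full rank with high probability, and we work on this event. Let $c_a^{K}$ and $h_a^{K}$ be the sums \eqref{eq:explicit} restricted to labels at most $fK$. They are the values of $c_a(\tau)$ and $h_a(\tau)$ at $\tau=0$.

\smallskip
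\emph{Step 1: truncated coefficients.} These are fixed polynomials in finitely many $\sigma_{\ell,i}^{-1}$ and finitely many real coordinates of the $G_\ell$. By Proposition~\ref{prop:single}(i) and Lemma~\ref{lem:overlap}, they converge in distribution, jointly in $a$ and $K$, to variables $\hat c_a^K$ and $\hat h_a^K$. These are given by the same polynomials, after two substitutions. The sequence $(\sigma_{\ell,i})_{i\in\cI_\ell}$ becomes a hard edge process with parameter $|\nu_\ell-\nu_{\ell-1}|$, each point repeated $f$ times. The matrix $G_\ell$ becomes an infinite Gaussian array. All these objects are independent, and their laws depend only on $\F$, $m$ and $\boldsymbol\nu$.

\smallskip
\emph{Step 2: removal of the cutoff.} Fix $a$, a number $A\geq1$ and $\delta\in(0,\frac12)$. Consider the event that each of the $2m$ matrices $B=B(X_\ell)$ and $B=B(X_\ell^*)$ satisfies
\[
\|B\|_\HS^2\le AN,\qquad \|B^{>K}\|_\HS^2\le\delta^2N,\qquad \eta(B)\le\delta^4 .
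\]
By Proposition~\ref{prop:single}, its probability is as close to one as we wish for large $N$. For this we choose $A$ large, independently of $\delta$, and then $K$ large.

Let $|\tau|=1/\delta$. The modified matrices satisfy $B(\tau)\le|\tau|B$ and $B(\tau)^2\le|\tau|^2B^2$. On our event, it follows that $\eta(B(\tau))\le1$ and $\|B(\tau)\|_\HS^2\le(A+1)N$. Lemmas~\ref{lem:fock}(i) and \ref{lem:second} then give
\[
\E_Q|c_a(\tau)|^2+\E_Qh_a(\tau)\le C_{a,A}.
\]
Now $\cT_a(\tau)$ is a polynomial in $\tau$. Cauchy's formula on the circle $|\tau|=1/\delta$, applied to the difference of its values at $1$ and $0$, yields
\[
\E_Q|c_a-c_a^K|^2+\E_Q\Big(\sqrt{h_a}-\sqrt{h_a^K}\Big)^2\le8\,C_{a,A}\,\delta^2 .
\]
Hence $c_a-c_a^K$ and $h_a-h_a^K$ tend to zero in probability as first $N\to\infty$ and then $K\to\infty$.

By Step~1 and the portmanteau theorem, $\hat c_a^K$ and $\hat h_a^K$ are therefore Cauchy in probability as $K\to\infty$. Call their limits $\hat c_a$ and $\hat h_a$. We conclude that $(c_a,h_a)_{a\ge0}$ converges to $(\hat c_a,\hat h_a)_{a\ge0}$ in finite-dimensional distributions.

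\smallskip
\emph{Step 3: the constant terms do not vanish.} Let $\mathbf g$ be the vector of real coordinates of those entries of $G_1,\dots,G_{m-1}$ whose two labels are both nonpositive. We view $\hat h_0^K$ as a polynomial in $\mathbf g$.

For $a=0$, the set $I_1$ is empty. There is exactly one choice of $(I_1,\dots,I_m)$ with no positive label. For any other choice, one of the minors has a column with a positive label, so it has lower degree in $\mathbf g$. Thus, for every $K$, the homogeneous part of $\hat h_0^K$ of top degree is $\hat h_0^0$. This is a positive multiple of $\prod_{\ell<m}|\det G_\ell[\le0,\le0]|^2$, so it is a nonzero polynomial.

Pass to a subsequence along which $\hat h_0^K$ converges almost surely, and condition on all variables other than $\mathbf g$. If polynomials of bounded degree converge almost everywhere, then their coefficients converge. So $\hat h_0$ is a nonzero polynomial in the Gaussian vector $\mathbf g$, and hence $\hat h_0>0$ almost surely. If $\nu_m=0$, then \eqref{eq:explicit} gives $|\hat c_0|^2=\hat h_0$. By Proposition~\ref{prop:exp}, it follows that $Y_N$ is injective with high probability, and that on this event
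\[
\Xi_N(z)=\sum_a\frac{c_a}{c_0}(-z)^a,\qquad \Upsilon_N(t)=\sum_a\frac{h_a}{h_0}\,t^a .
\]

\smallskip
\emph{Step 4: tightness.} The ratios $h_a/h_0$ are the elementary symmetric functions of a family of positive numbers. So $h_a/h_0\le(h_1/h_0)^a/a!$, and $\Upsilon_N$ is tight in the space of entire functions.

For $\Xi_N$, fix $R\ge1$. By Proposition~\ref{prop:single}(ii), (iii) and Lemma~\ref{lem:fock}(ii), the sum $\sum_pR^p\theta_p(B)$ is bounded in probability as $N\to\infty$, for each of the $2m$ matrices $B$. Lemma~\ref{lem:second} with $\tau=1$ then gives
\[
\E_Q|c_a|^2\le A_N\,R^{-2a}\qquad\text{for all }a\ge0,
\]
where $A_N$ depends only on the factors and is bounded in probability. Hence $\sum_a(R/2)^a|c_a|$ is bounded in probability. Since $R$ is arbitrary and $\hat c_0\ne0$, the sequence $\Xi_N$ is tight as well.

Tightness and the convergence of the coefficients prove that $(\Xi_N,\Upsilon_N)$ converges to
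\[
\Big(\sum_a\frac{\hat c_a}{\hat c_0}(-z)^a,\ \sum_a\frac{\hat h_a}{\hat h_0}\,t^a\Big).
\]
By Step~1, the law of this pair does not depend on $\xi_1,\dots,\xi_m$. If $\boldsymbol\nu=0$, the Cauchy--Binet formula gives $\hat c_a^K=\Tr\Lambda^a(D_1G_1\cdots D_mG_m)$ and $\hat h_a^K=\|\Lambda^a(M)\|_\HS^2$. This is the stated representation. \qed

\subsection{Proofs of Theorems~\ref{thm:eig} and \ref{thm:sv}}

The zeros of $\Xi_N$ are the eigenvalues of $Y_N$. The zeros of $\Upsilon_N$ are the points $-Ns_k(Y_N)^2$, each repeated $f$ times. Both limit functions equal $1$ at the origin. By Hurwitz's theorem, the counting measure of the zeros depends continuously on an entire function that is not identically zero. Theorem~\ref{thm:char} therefore gives the joint convergence of the two point processes, the universality of their joint law, and the absence of a point at $0$.

To identify the limits, we may now take the factors to be Gaussian. If $\nu_m=0$, the eigenvalues then have the same law as for a product of square induced Ginibre matrices with parameters $\nu_1,\dots,\nu_m$ \cite{IK14}. We use three known results.
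\begin{enumerate}
\item For $\F=\HH$, the eigenvalue correlation functions converge locally uniformly to those in Theorem~\ref{thm:eig}(i); see \cite[Theorem~1.3 and Section~5.1]{AAL26}.
\item For $\F=\C$, the eigenvalues are determinantal, and their kernel is the series in Theorem~\ref{thm:eig}(ii) truncated to $k<N$; see \cite{AB12,ARRS16}.
\item For $\F=\C$, the points $Ns_k(Y_N)^2$ are determinantal, and their kernel converges to the one in Theorem~\ref{thm:sv}, locally uniformly on $(0,\infty)^2$; see \cite[Theorem~5.3]{KZ14}.
\end{enumerate}
In each case, all moments of the number of points in a compact set stay bounded. By uniform integrability, the correlation measures converge to those of the limiting process. This gives the stated formulas. \qed

\end{document}
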